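# PVASS Reachability by Induction on the Number of Counters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guttenberg, Keskin, and Meyer proved that reachability in pushdown vector addition systems with states (PVASS) is decidable, in $\mathfrak F_{\omega^{d+3}}$ for $d$ counters. We give a short proof, which yields $\mathfrak F_{\omega^{d+1}}$. It bounds the length of a shortest run, so the algorithm is exhaustive search. We rely only on Parikh's theorem and basic facts about Presburger arithmetic and polyhedral cones. In particular, we do not assume that VASS reachability is decidable.

## 1 Introduction

A PVASS is a finite automaton with a stack and $d$ counters that have to stay non-negative. Whether reachability is decidable for this model was open for a long time, until Guttenberg, Keskin, and Meyer [6] gave a Hyper-Ackermann algorithm. It refines nested grammars until they satisfy a list of perfectness conditions. The refinement uses Karp-Miller trees, coverability grammars, and a search for witness trees, and its analysis needs a new length function theorem. We prove their theorem, with a slightly better bound, without these constructions.

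**Techniques**: The first idea is to carry a property of sets through the induction, in place of a data structure. A set is *tame* if, inside every linear set, it is asymptotically a union of linear sets of bounded size. Tame sets are closed under positive existential definitions, and their minimal elements are small. We never compute with them. Hence we may follow one arbitrary run, and we are done as soon as it falls into some tame subset of the reachability relation.

The second idea is to separate the existence of a pump from its size. We build a pump, of any size, out of pieces that are tame by induction on the number of counters. Tameness then shrinks it. The main step is a dichotomy for run trees (Lemma 11). Either a tree is a single path whose side trees keep a counter bounded, or the leftmost obstruction to this shape lets us raise one more counter.

The third idea is to use a single derivation $A\Rightarrow^*\alpha A\beta A\gamma$ to turn the effects of $A$ into a semigroup. The cone of this semigroup replaces the characteristic equations, and one iteration lemma serves both automata and grammars.

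**Related Work**: The closest work is [6], which contains the only earlier proof we know. We take three ideas from it:

- A balanced parse tree has a logarithmic deficit, which pumping can pay for (their wide tree theorem).
- Pumps can be found by ignoring counters, in the style of Rackoff [14], with an integer pump for the last counter.
- Counters can grow horizontally as well as vertically.

Tameness is a non-algorithmic variant of the asymptotic overapproximations of Guttenberg, Czerwiński, and Lasota [5]. The dimension argument in Lemma 4 is theirs, and Proposition 2 is a version of their theorem on monotone extended VASS, which we reprove. The underlying scheme goes back to Mayr, Kosaraju, and Lambert [12, 7, 8]. Dimension as a rank is due to Leroux and Schmitz [11], and folding a path into an automaton to Atig and Ganty [1]. Lemma 5 is a quantitative form of an argument of Valk and Jantzen [16].

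The case $d=1$ was first solved in [2]. Inductive invariants give a short proof for VASS [9] and have recently settled branching VAS [3]. PVASS weakly compute every $F_\alpha$ with $\alpha<\omega^\omega$ [10], which explains why such functions appear in our bounds.

**Structure**: Section 2 derives the theorem from two propositions. Section 3 develops tame sets, Section 4 turns pumps into runs, and Section 5 finds the pumps. Section 6 closes the induction.

## 2 Proof Outline

We write $F_\alpha$ for the fast-growing functions and $\mathfrak F_\alpha$ for the corresponding complexity classes [15].

**Theorem 1.** *Reachability in PVASS with $d$ counters is decidable in $\mathfrak F_{\omega^{d+1}}$. If $d$ is part of the input, it is decidable in $\mathfrak F_{\omega^\omega}$.*

### 2.1 Model

A *step* with $d$ counters and $m$ outputs is a triple $(x,y,z)\in\mathbb N^d\times\mathbb N^d\times\mathbb Z^m$ of *source*, *target*, and *output*. Its *effect* is $\Delta(x,y,z)=(y-x,z)$. Its *shifts* are the steps $(x+h,y+h,z)$ with $h\in\mathbb N^d$. A *relation* is a set of steps closed under shifts. We compose steps by
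$$(x,y,z);(y,y',z')=(x,y',z+z'),$$
and sets of steps elementwise. In a composition of relations, a single step stands for the set of its shifts.

An *automaton* is a finite graph in which every edge $e$ carries a relation $R_e$. The relation $R_{st}$ is the union of the compositions along all paths from $s$ to $t$. The empty path contributes the shifts of the zero step.

A *grammar* has rules $A\to XY$, and every terminal $\tau$ carries a relation $R_\tau$. A *run tree* is a parse tree labelled by steps. A leaf $\tau$ has a label in $R_\tau$, and an inner node is labelled by the composition of its children's labels. The relation $R_X$ consists of the root labels of run trees for the symbol $X$.

### 2.2 Tameness

We write $|v|$ for the 1-norm, $[d]$ for $\{1,\dots,d\}$, and $E^*$ for the set of finite sums of elements of $E$. A linear set $L=v+P^*\subseteq\mathbb Z^\ell$ comes with its base $v$ and its periods $P$, and $|L|\ge1$ is its size in unary. An *interior ray* of $L$ is a sequence $a_k=a_0+kw$, $k\in\mathbb N$, of points of $L$, where $w$ is a combination of all periods with positive rational coefficients. A *bound* is a non-decreasing function $f$ on the positive integers with $f(n)>n$.

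**Definition.** A set $X\subseteq\mathbb Z^\ell$ is *$f$-tame* if, for every linear set $S$ and every $a\in X\cap S$, there is a linear set $L$ such that

- $a\in L\subseteq S$ and $|L|\le f(|S|)$, and
- $X$ *fills* $L$: every interior ray of $L$ has $a_k\in X$ for all $k\ge f(|S|+|a_0|+|w|)$.

For example, $\{(x,y)\in\mathbb N^2 : y\le 2^x\}$ fills $\mathbb N^2$. An automaton or grammar is *$f$-tame* if its edge or terminal relations are $f$-tame and its size, counting $d$ and $m$ but not the relations, is at most $f(1)$.

We measure the growth of bounds with the operators
$$\Phi_0(f)(n)=f^{n+1}(n),\qquad \Phi_{i+1}(f)(n)=\Phi_i^{n+1}(f)(n),$$
where exponents denote iteration. They are monotone and satisfy $f\le\Phi_i(f)\le\Phi_{i+1}(f)$. For $F_0(n)=n+1$ we have $\Phi_i(F_0)=F_{\omega^i}$. The letter $c$ denotes constants that depend only on $d$ and $m$, in a primitive recursive way.

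**Proposition 2 (Automata).** *In an $f$-tame automaton, all relations $R_{st}$ are $\Phi_0^c(f)$-tame.*

**Proposition 3 (Grammars).** *In an $f$-tame grammar with $d$ counters, all relations $R_X$ are $\Phi_d^c(f)$-tame.*

*Proof of Theorem 1.* The usual conversion of pushdown automata gives a context-free grammar for the sequences of counter updates that the states and the stack permit. Padding with zero updates, we bring its rules into the form $A\to XY$. We give an update $v\in\mathbb Z^d$ the relation $\{(x,y,1):y=x+v\}$, so the output is the length of the run.

Let $n$ be the unary size of the instance. We apply Proposition 3, fix the source and the target by Lemma 4, and take a small element by Lemma 5. If there is a run, there is thus one of length at most
$$\Phi_d^c(F_0)(n)\le F_{\omega^{d+1}}(n+c)\le F_{\omega^\omega}(n+c+d).$$
Trying all words up to this length adds an elementary overhead, which the classes absorb. ∎

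### 2.3 Small Numbers

In each proof, the given sets are $f$-tame and an operator $\Phi$ is fixed. It is $\Phi_0$ up to and including Section 5.1, and $\Phi_{d-1}$ afterwards. Let $n\geq 1$ be the size of the parameters under consideration, such as a linear set $S$, a ray, or a threshold $T$.

A number or finite object is *small* if its unary size is at most $\Phi^c(f)(n)$. A set is *tame* if it is tame for the bound $\Phi^c(f)(\max(n,\cdot))$. The thresholds in "fills" and the factors hidden by $O(\cdot)$ are small. **The element $a$ and its run are never parameters.**

A primitive recursive function of small numbers is small. So is the result of iterating $\Phi^c(f)$ a small number of times on a small number. Moreover, $\Phi(g)(k)$ only depends on the values of $g$ from $k$ on, so
$$\Phi(g(\max(n,\cdot)))\le\Phi(g)(\max(n,\cdot)).$$
Hence our results can be applied to sets that were themselves shown to be tame, at the price of a larger $c$. The nesting depth of such applications depends only on $d$ and $m$, except in Section 6, where we count it.

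To show that $X$ is tame, we are given $S$ and $a\in X\cap S$. It suffices to find a tame set $Y$ with $a\in Y\subseteq X$, where $S$ counts as a parameter. Indeed, $Y$ then provides the set $L$.

## 3 Tame Sets

We use three standard facts. In each, the classical construction bounds the size of the result by a primitive recursive function of the input.

- A set defined in Presburger arithmetic is a finite union of linear sets [4].
- The Parikh image of a context-free language is a finite union of linear sets [13].
- The cone of a finite set $V\subseteq\mathbb Z^\ell$ is cut out of its span by finitely many inequalities $\varphi\ge0$, one for each facet. Each $\varphi$ is an integer linear form that is not identically zero on $V$. The relative interior is the set where all these forms are positive. It is also the set of combinations of $V$ with all coefficients positive.

### 3.1 Closure and Small Elements

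**Lemma 4.** *A set that is defined from tame sets and Presburger constraints by a small formula over $\wedge,\vee,\exists$ is tame.*

*Proof.* For a Presburger set $X$, choose $L$ inside $X\cap S$. Unions are immediate. After passing to disjunctive normal form, it remains to handle one projection and one conjunction.

Let $\pi$ be a projection, $X$ tame, $a\in X$, and $\pi a\in S$. Choose a small linear $S'\subseteq\pi^{-1}S$ that contains $a$, and take $L\subseteq S'$ from the tameness of $X$. Let $a_0+kw$ be an interior ray of $\pi L$. For a small $N\geq 1$ we have $Nw=\pi w'$, where $w'$ is a small positive integer combination of the periods of $L$. Lift $a_0,\dots,a_{N-1}$ to small points of $L$. The rays in direction $w'$ from these points are interior, and together they project onto the given ray. So $\pi X$ fills $\pi L$.

Let $X=\bigcap_i\pi_i^{-1}X_i$ with linear maps $\pi_i$ and tame sets $X_i$, and let $a\in X\cap S$. Take $L_i$ with $\pi_ia\in L_i\subseteq\pi_iS$ from the tameness of $X_i$. Choose a small linear set $L$ with
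$$a\in L\subseteq S\cap\bigcap_i\pi_i^{-1}L_i.$$
If the affine hull of $L$ is smaller than that of $S$, start again with $L$ in place of $S$. This happens at most $\dim S$ times.

Otherwise, the sets $\pi_iL\subseteq L_i\subseteq\pi_iS$ have the same affine hull. The cone of periods of $\pi_iL$ is contained in that of $L_i$ and has the same span, so the inclusion also holds for the relative interiors. Hence $\pi_i$ maps interior rays of $L$ to interior rays of $L_i$, and $X$ fills $L$. ∎

**Lemma 5.** *If $X\subseteq\mathbb Z^\ell$ is tame and $a\in X$, there is a small $a'\in X$ with $|a'_i|\le|a_i|$ for all $i$.*

*Proof.* A non-empty intersection $X\cap S$ contains an element that is small in terms of $|S|$: follow the ray from the base of $L$ along the sum of its periods.

Let $s_0=0$. Let $s_{j+1}>s_j$ bound these elements for all $S$ that arise from $\mathbb Z^\ell$ by fixing some coordinates to values in $[-s_j,s_j]$. One of the intervals $(s_j,s_{j+1}]$ with $0\le j\le\ell$ contains no $|a_i|$. Fix the coordinates of $a$ with $|a_i|\le s_j$. Some $a'\in X$ of norm at most $s_{j+1}$ agrees with $a$ on them. On the other coordinates, $|a_i|>s_{j+1}$. ∎

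### 3.2 Sums

The next lemma says that a sum is close to a facet (F), or lies in a family of sums that moves into the interior of the cone (I).

**Lemma 6.** *Let $E\ne\emptyset$ be tame, $\eta$ a small integer affine map, $S$ a linear set, and $a\in S$ with $\eta(a)\in E^*$. One of the following holds.*

- **(F)** *A small integer linear form $\varphi$ is non-negative and not identically zero on $E$, and $\varphi(\eta(a))$ is small.*
- **(I)** *There is a small linear set $L$ with $a\in L\subseteq S$ and the following property. Take as parameters an interior ray $(a_k)$ of $L$ and an element $\delta$ of the group generated by $E$. For all $k$ above a small threshold, $\eta(a_k)-\lfloor\sqrt k\rfloor\delta$ is a non-empty sum of $O(k)$ small elements of $E$.*

*Proof.* Cover $E$ by small linear sets $e_j+P_j^*$ that it fills. We may assume $e_j\in E$. Indeed, if $e_j+P_ju\in E$ with $u\in\mathbb N^{P_j}$, Lemmas 4 and 5 give a small $u'\in\mathbb N^{P_j}$ with $u'\le u$ and $e_j+P_ju'\in E$. We use these points as new bases.

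Let $V$ list all bases and periods, so $E^*\subseteq V^*$. For a small $\kappa$, the set $E$ contains $e_j$, $e_j+\kappa\sum P_j$, and $e_j+p+\kappa\sum P_j$ for all $j$ and all $p\in P_j$. These vectors form a small set $E_1$. The sets $E_1$, $V$, and $E$ generate the same group.

Choose a small linear $L\subseteq S\cap\eta^{-1}(V^*)$ that contains $a$. The linear part $\eta'$ of $\eta$ maps the periods of $L$ into the cone of $V$. If one facet form $\varphi$ vanishes on all these images, then $\varphi\circ\eta$ is constant on $L$, and (F) holds.

Otherwise, let $a_0+kw$ be an interior ray of $L$. Then $\eta'(w)$ lies in the relative interior of the cone. So for a small $N\geq 1$,
$$N\eta'(w)=\sum E_1+\sum_j(\beta_je_j+w_j),$$
where the $\beta_j\ge1$ are small integers and $w_j$ is a small positive integer combination of $P_j$. For a small $\kappa\geq 1$, all points $e_j+\kappa w_j$ lie in $E$, and
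$$\kappa(\beta_je_j+w_j)=(\kappa\beta_j-1)e_j+(e_j+\kappa w_j).$$
With $M=\kappa N$, the vector $M\eta'(w)$ is therefore a small sum of elements of $E$ in which every element of $E_1$ occurs. Write $k=k'M+k''$ with $0\le k''<M$. Then
$$\eta(a_k)-\lfloor\sqrt k\rfloor\delta=k'\cdot M\eta'(w)+\big(\eta(a_{k''})-\lfloor\sqrt k\rfloor\delta\big).$$
The bracket is an integer combination of $E_1$ with coefficients $O(\sqrt k)$. The first term supplies every element of $E_1$ at least $k'$ times. Above a small threshold, all coefficients are positive. ∎

**Lemma 7.** *Propositions 2 and 3 hold for $d=0$.*

*Proof.* We first show that $E^*$ is tame if $E\subseteq\mathbb Z^m$ is, by induction on the dimension of the span of $E$. The case $E\subseteq\{0\}$ is clear. Otherwise, apply Lemma 6 to $a\in E^*\cap S$, with $\eta$ the identity. In case (I), the choice $\delta=0$ shows that $E^*$ fills $L$. In case (F), $a$ is the sum of at most $\varphi(a)$ elements of $E$ and one element of $(E\cap\ker\varphi)^*$. These sums form a tame subset of $E^*$, by induction and Lemma 4.

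Without counters, the order of the terminals is irrelevant. By Parikh's theorem, $R_X$ is a small union of sets $E_0+E_1^*+\dots+E_k^*$, where $k$ is small and each $E_i$ is a small Minkowski sum of terminal relations. So $R_X$ is tame. Automata are right-linear grammars. ∎

### 3.3 Ignoring Counters

Let $K\subseteq[d]$. Regard the source and target entries in $K$ of every terminal step as $2|K|$ additional outputs. This gives a grammar with $d-|K|$ counters, which reports the sum $p$ of all sources and the sum $p'$ of all targets on $K$. Extend its steps by all $x,y\in\mathbb N^K$ with $x\ge p$ and $y=x-p+p'$, and drop the new outputs. We call the resulting relations $R^K_X$.

The condition $x\ge p$ pays for all terminal steps in advance, so $R^K_X\subseteq R_X$. Conversely, every step of $R_X$ lies in $R^K_X$ after a large enough shift on $K$. If Proposition 3 holds for $d-|K|$ counters, then $R_X^K$ is tame.

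In particular, $R^{[d]}_X$ is tame by Lemma 7 and has the same effects as $R_X$. By Lemma 5, every non-empty $R_X$ contains a small step. The same holds for automata.

## 4 Iteration Lemma

A *context* is a step $((x,y),(x',y'),z)$ with $2d$ counters. It *turns* a step $(x',y',z')$ into $(x,y,z+z')$. A *loop* of a relation $R$ is a context all of whose shifts turn elements of $R$ into elements of $R$.

Let $J\subseteq[2d]$. A *$J$-pump* for a step $(x,y,z)$ is a loop $(h,h',z')$ such that $h\le(x,y)$ and $h<h'$ hold in every coordinate from $J$.

**Lemma 8.** *Let $R$ be a relation that contains a tame relation with the same effects. Assume there are small steps $u_0,u_1,u_2$ with*
$$u_0;R;u_1;R;u_2\subseteq R.\tag{1}$$
*For every linear set $S$ and every $a\in R\cap S$, one of the following holds.*

- **(F)** *There are a small integer linear form $\varphi$ and a small $N$ such that $\varphi\Delta$ is not constant on $R$, is at least $-N$ on $R$, and is at most $N$ at $a$.*
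- **(I)** *There are a small linear set $L$ with $a\in L\subseteq S$ and a set $J\subseteq[2d]$ on which $a$ has small entries, such that $R$ fills $L$ provided $a$ has a small $J$-pump.*

*Proof.* Shrink $S$ around $a$ so that it consists of steps. Let $\bar e=\Delta u_0+\Delta u_1+\Delta u_2$. The set $E=\Delta(R)+\bar e$ is tame, and it is closed under addition by (1). Apply Lemma 6 with $\eta=\Delta+\bar e$. Its case (F) gives ours, since $\varphi(e)>0$ implies $\varphi(2e)\ne\varphi(e)$.

In case (I), let $J$ consist of the coordinates in $[2d]$ that are constant on $L$. Let $(h,h',z')$ be a small $J$-pump, and let $a_k=(x_k,y_k,z_k)$ be an interior ray of $L$. Then $(x_k,y_k)$ agrees with $a$ on $J$ and is at least $k$ elsewhere.

*Pumping.* For $k$ above a small threshold, we can apply the pump $j=\lfloor\sqrt k\rfloor$ times from $(x_k,y_k)$. We arrive at
$$(x',y')=(x_k,y_k)+j(h'-h),$$
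and all entries of this vector are at least $j$. It remains to show that $a'=(x',y',z_k-jz')$ lies in $R$.

The pump adds a fixed small vector $\delta$ to the effect of a step. As $E+\delta\subseteq E$, this vector lies in the group generated by $E$. Lemma 6 gives
$$\Delta a'+\bar e=\eta(a_k)-j\delta=e_1+\dots+e_M$$
with small $e_i\in E$ and $1\le M=O(k)$.

*Ordering.* We order the summands in $M$ rounds. A vector that occurs $M'$ times in total is to occur $\lfloor tM'/M\rfloor$ times in the first $t$ rounds. The number of distinct vectors is small, so all partial sums stay within $O(1)$ of the segment from $0$ to the total. By Lemmas 4 and 5, applied to the tame relation inside $R$, there are small steps $\sigma_i\in R$ with $\Delta\sigma_i+\bar e=e_i$.

*Balancing.* Define a word of steps by $W(\sigma_i)=\sigma_i$ and, for longer lists,
$$W(\text{list})=u_0\;W(\text{first half})\;u_1\;W(\text{second half})\;u_2.$$
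By (1), every composition of shifts along this word lies in $R$. The word $W(\sigma_i,\dots,\sigma_{i'})$ has effect $e_i+\dots+e_{i'}-\bar e$. So the whole word $W(\sigma_1,\dots,\sigma_M)$ has effect $\Delta a'$.

A prefix of the whole word consists of $O(\log k)$ complete words $W(\cdot)$, which cover an initial part of the list, and $O(\log k)$ letters $u_i$. Started in $x'$, the counters thus stay within $O(\log k)$ of the segment from $x'$ to $y'$. They never drop below $\lfloor\sqrt k\rfloor-O(\log k)$. Above a small threshold, this exceeds the source of every letter. Hence $a'\in R$. ∎

## 5 Up- and Down-Pumping

We show that a step has a small pump unless it lies in a set that is tame by induction on $d$.

### 5.1 Simple Case: Automata

Assume Proposition 2 for fewer than $d$ counters. Consider a strongly connected automaton with non-empty edge relations, and fix states $s,t$.

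**Lemma 9.** *Let $K\subseteq[d]$ and $T\in\mathbb N$. There are tame sets $Q_p\subseteq R_{pt}$ such that, for every $(x,y,z)\in R_{pt}\setminus Q_p$, some small $(h,h',z')\in R_{ps}$ has $h\le x$ on $K$ and $h'\ge T$ everywhere.*

*Proof.* We use induction on $|K|$. For $K=\emptyset$, shift a small step of $R_{ps}$ by $T$. Otherwise, let $Q'_p$ be the union of the sets for all $K\setminus\{i\}$ with $i\in K$, and let $b$ bound the corresponding small steps.

Let $B_{pp'}\subseteq R_{pp'}$ be given by the runs that keep all counters in $K$ below $b$. This set is tame, because these counters can be stored in the state. Put
$$Q_p=Q'_p\ \cup\ B_{pt}\ \cup\bigcup_{e:\,p'\to p''}B_{pp'};R_e;Q'_{p''}.$$

A run for a step outside $Q_p$ has a first configuration $(p'',x'')$ with $x''_i\ge b$ for some $i\in K$, and the rest of the run is not in $Q'_{p''}$. The hypothesis for $K\setminus\{i\}$ gives a step $u\in R_{p''s}$ of norm at most $b$. Its source is at most $x''$ on all of $K$, and its target is at least $T$.

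If the configuration is the initial one, we are done. Otherwise, shift the prefix of the run outside $K$ until a shift of $u$ can be appended. This gives an element of the tame set $B_{pp'};R_e;u$ whose source equals $x$ on $K$ and whose target is at least $T$. Apply Lemma 5 to the elements of this set with target at least $T$. ∎

*Proof of Proposition 2.* The *rank* of an automaton is the largest affine dimension of a set $\Delta(R_{st})$. It is at most $d+m$. We use induction on $d$, starting from Lemma 7, and then on the rank. Delete the edges with empty relation. A path enters each strongly connected component at most once, so by Lemma 4 we may assume that the automaton is strongly connected.

Let $a\in R_{st}\cap S$. Lemma 8 applies with $u_0=u_2=0$ and a small $u_1\in R_{ts}$.

In case (I), let $T$ be a small number above the entries of $a$ on $J$. Apply Lemma 9 to the source coordinates in $J$ and, in the reversed automaton, to the target coordinates in $J$. Either $a$ lies in a tame subset of $R_{st}$, or we obtain small steps $(h,h',z_1)\in R_{ss}$ and $(g',g,z_2)\in R_{tt}$. Then $((h,g),(h',g'),z_1+z_2)$ is a small $J$-pump, and $R_{st}$ fills $L$.

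In case (F), let $\mu(p)=\min\varphi\Delta(R_{sp})$. The minimum exists and is small, because $R_{sp}$ and $R_{pt}$ contain small steps. Give a step $u$ on an edge $p\to p'$ the *weight*
$$\mu(p)+\varphi\Delta(u)-\mu(p')\in\mathbb N.$$
Along a run, the $\mu$-terms telescope. So a run for $a$ has only a small number of steps of positive weight.

Restrict every edge to its steps of weight zero. In the resulting automaton, $\varphi\Delta$ is constant on each relation. It is not constant on any original $R_{pp'}$, since $\Delta(R_{pp'})$ contains a translate of $\Delta(R_{st})$. So the rank has dropped, and the new relations are tame. Now $a$ lies in a small composition of new relations and edge relations, which is a tame subset of $R_{st}$. ∎

### 5.2 Summaries

From now on, $d\ge1$, $\Phi=\Phi_{d-1}$, and Proposition 3 holds for fewer than $d$ counters. For the rest of Section 5, the grammar is *strongly connected*: all $R_X$ are non-empty, and every symbol occurs in some sentential form of every non-terminal.

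Let $Q=(Q_X)$ be a family of relations indexed by the symbols. It is a *summary* if $Q_X\subseteq R_X$, with equality for terminals. A *$Q$-tree* is defined like a run tree, except that a leaf may be any symbol $X$ with a label in $Q_X$. We need three constructions.

**Paths.** The automaton $C(Q)$ has $2d$ counters, and its states are the symbols. A rule $A\to XY$ gives two edges:

- from $A$ to $Y$, with the steps $((x,y),(x',y),z)$ where $(x,x',z)\in Q_X$;
- from $A$ to $X$, with the steps $((x,y),(x,y'),z)$ where $(y',y,z)\in Q_Y$.

Its relations $C(Q)_{AX}$ describe downward paths whose side trees have labels in $Q$. We write $C$ for $C(R)$. The elements of $C_{AA}$ are loops of $R_A$.

**Linear trees.** The relation $\mathrm{Lin}(Q)_X$ consists of the root labels of the $Q$-trees for $X$ in which no node has two inner children.

**Bounded trees.** Let $\emptyset\ne K\subseteq[d]$ and $b\in\mathbb N$. Consider the $Q$-trees for $X$ in which every inner node has source and target at most $b$ on $K$. The relation $\mathrm{Bnd}_{K,b}(Q)_X$ consists of the shifts of their root labels.

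Both $\mathrm{Lin}(Q)$ and $\mathrm{Bnd}_{K,b}(Q)$ contain $Q$, and they are summaries if $Q$ is.

**Lemma 10.** *If $Q$ is tame and $b$ is small, then $C(Q)$, $\mathrm{Lin}(Q)$, and $\mathrm{Bnd}_{K,b}(Q)$ are tame.*

*Proof.* For $C(Q)$ this is Proposition 2. We get $\mathrm{Lin}(Q)$ by applying contexts from $C(Q)$ to steps from $Q$, so Lemma 4 applies.

For $\mathrm{Bnd}_{K,b}(Q)$, store the source and target values on $K$ in the non-terminals. The new terminals are the relations $Q_X$ and $Q_X;Q_Y$, with these values fixed to numbers up to $b$ and projected away. The relations $Q_X;Q_Y$ handle nodes with two leaves, the only place where the intermediate values may exceed $b$. The new grammar is small and has fewer than $d$ counters. ∎

Every element of $C_{AX}$ has a shift in the tame relation $C(R^{[d]})_{AX}$. In particular, $C_{AX}$ contains a small context for every non-terminal $A$.

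### 5.3 Hard Case 1: Covering a Threshold

Fix a non-terminal $A_0$ and a threshold $T$. For $I\subseteq[2d]$, an *$I$-cover* of $(x,y,z)\in R_A$ is a context $(h,h',z')\in C_{AA_0}$ with $h\le(x,y)$ on $I$ and $h'\ge T$ everywhere.

**Lemma 11.** *For every $I\subseteq[2d]$ there is a tame summary $Q^I$ such that every step in $R_A\setminus Q^I_A$ has an $I$-cover. If $I\ne[2d]$, the cover can be chosen small.*

*Proof.* We use induction on $|I|$. For $I=\emptyset$, let $Q^I_A=\emptyset$ for all non-terminals $A$, and shift a small element of $C_{AA_0}$ by $T$.

Let $I\neq\emptyset$. Put $Q=\bigcup_{i\in I}Q^{I\setminus\{i\}}$, and let $b$ bound the small covers for the sets $I\setminus\{i\}$. The statement is invariant under mirroring, which reverses the rules and swaps sources with targets. We may therefore assume that $K=I\cap[d]$ is non-empty and that, unless $I=[2d]$, some target coordinate $d+j$ is missing from $I$.

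*The summary.* Let $\pi$ delete the outputs and the counters outside $K$. Call a family $H$ *admissible* if it arises from $\pi Q$ by adding the shifts of some steps whose entries are all below $b$. By Lemmas 4 and 10, the families $\mathrm{Lin}(H)$ are tame with a common bound. Hence there is a small $b'\ge b$ with the following property.

> $(*)$ Let $H$ be admissible and $(x,y)\in\mathrm{Lin}(H)_A$, where all entries of $x$ are below $b$ and $y_i>b'$. Then $(x,y+v)\in\mathrm{Lin}(H)_A$ for some $v\in\mathbb N^K$ with $v_i\ge b$.

To see this, apply tameness with $S=\{x\}\times\mathbb N^K$, and let $b'$ bound the size of the resulting $L$. If $y_i>b'$, some period of $L$ is positive in this coordinate. Follow the ray from $(x,y)$ along the sum of the periods. We define
$$Q'=\mathrm{Bnd}_{K,b'}(Q),\qquad Q^I=\mathrm{Lin}(Q').$$

*Calm trees.* An inner node of a $Q$-tree is *high* if its source is at least $b$ on some counter in $K$. It *overflows* if its target exceeds $b'$ on some counter in $K$. The tree is *calm* if no inner node is high and no overflowing node has an inner node to its right. Ancestors and descendants of a node do not count as lying to its right.

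**Claim.** *The root label $u$ of a calm tree lies in $Q^I$. If some node overflows, $Q^I$ also contains, for the same symbol, a step $u'$ with $\pi u'=\pi u+(0,v)$, where $v\in\mathbb N^K$ has an entry at least $b$.*

For a single leaf this is clear. Otherwise, the *spine* is the path that starts at the root and moves to the rightmost inner child for as long as there is one. A side tree of the spine that is not a leaf is the left sibling of a spine node. None of its nodes overflows, so its label lies in $Q'$. This shows $u\in Q^I$.

The source and the target of such a side tree are sources of spine nodes, and hence below $b$ on $K$. Adding the shifts of these projected labels to $\pi Q$ gives an admissible $H\subseteq\pi Q'$. An overflowing node has to lie on the spine, and its projected label lies in $\mathrm{Lin}(H)$. Increase its target by $(*)$, and shift the leaves to its right by the same $v$. This gives $\pi u+(0,v)\in\mathrm{Lin}(H)$. Finally, lift all leaf labels from $H$ to $Q'$, and shift them outside $K$ so that they compose. This proves the claim.

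*Finding the cover.* Let $(x,y,z)\in R_A\setminus Q^I_A$. Take a run tree for it, and cut it at the topmost nodes with labels in $Q$. We obtain a $Q$-tree in which no inner node has its label in $Q$. By the claim, it is not calm.

We walk down from the root. The invariant is that the current subtree is not calm, while all subtrees we have passed on the left are calm.

1. If the current node is high, we stop.
2. Otherwise, if its left subtree is not calm, we go left.
3. Otherwise, the right child is an inner node, since else the current subtree would be calm. We go right. If the left subtree has an overflowing node, we replace its root label $u$ by the step $u'$ from the claim and stop. If it has none, the right subtree is not calm, and we continue.

We stop at an inner node, say with symbol $A'$. Its label is not in $Q$. On $K$, the labels to the left of our path lead from $x$ to a vector that is at least the source of this node, and at least $b$ on some counter $i\in K$. The labels to the right are unchanged. By induction, the label of the node has an $(I\setminus\{i\})$-cover $\gamma$ of norm at most $b$.

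Read the side labels of the path as edges of $C$, and append $\gamma$. On the coordinates in $I$, this sequence can be fired from $(x,y)$. After raising the other coordinates far enough, it can be fired altogether. Its composition is an $I$-cover.

*Shrinking the cover.* Let $I\ne[2d]$. The labels on the left lie in $Q^I$ by the claim. Raising the coordinate $d+j\notin I$ far enough puts all labels on the right into $R^{\{j\}}$. Our cover then belongs to the tame relation
$$C\big(Q^I\cup R^{\{j\}}\big)_{AA'}\,;\,\gamma\ \subseteq\ C_{AA_0}.$$
Apply Lemma 5 to the elements of this relation whose target is at least $T$. It yields a small one whose source is no larger than that of our cover. This is a small $I$-cover. ∎

### 5.4 Hard Case 2: Pumping All Coordinates

For $I=[2d]$, Lemma 11 does not bound the cover. We get around this by restricting attention to steps with one large entry. What matters is that "large" depends only on the grammar.

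**Lemma 12.** *There is a small $b_0$, independent of $T$, such that for all non-terminals $A$, all $J\subseteq[2d]$, and all $T$ there is a tame $Y\subseteq R_A$ with the following property. If $(x,y,z)\in R_A\setminus Y$, all entries of $(x,y)$ on $J$ are below $T$, and some entry of $(x,y)$ is at least $b_0$, then $(x,y,z)$ has a small $J$-pump.*

*Proof.* Call a context *strict* if it increases all $2d$ coordinates. If $C_{AA}$ contains a strict context, so does $C(R^{[d]})_{AA}$, and Lemmas 4 and 5 give a small one, $\gamma_A$. Let $T_0$ bound the norms of these contexts. Let $b_0$ bound the small covers from Lemma 11 for the threshold $T_0$, all $A_0$, and all $I\ne[2d]$.

Now take $A_0=A$. For a step with entries below $T$ on $J$, a $J$-cover for the threshold $T$ is a $J$-pump. If $J\ne[2d]$, we can therefore take $Y=Q^J_A$. The same choice works if $J=[2d]$ and $C_{AA}$ has no strict context. A cover would then be strict, so all steps in question lie in $Y$.

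It remains to treat $J=[2d]$ when $\gamma_A$ exists. Let $Y=\bigcup_iQ_A^{[2d]\setminus\{i\}}$, taken for the threshold $T_0$. If entry $i$ of $(x,y)$ is at least $b_0$, the small $([2d]\setminus\{i\})$-cover has a source that is at most $(x,y)$ everywhere. Its target enables $\gamma_A$. Appending $T$ copies of $\gamma_A$ gives a small $J$-pump. ∎

## 6 Rank and Complexity

### 6.1 Proof of Proposition 3

We use induction on $d$, starting from Lemma 7. The *rank* of a grammar is the largest affine dimension of $\Delta(R_A)$ over the non-terminals $A$. By an inner induction on $r\le d+m$, we find constants $c_r$ such that
$$\text{an $f$-tame grammar of rank at most $r$ with $q$ non-terminals has $\Phi_{d-1}^{c_rq}(f)$-tame relations.}\tag{2}$$
This implies the proposition, because $q\le f(1)$ and so
$$\Phi_{d-1}^{c_rq}(f)(n)\le\Phi_d(f)(n+c_rq)\le\Phi_d^c(f)(n).$$

Delete the symbols with empty relation and the rules that use them. Treat the strongly connected components bottom-up, with the non-terminals of lower components as terminals. The exponents in (2) add up, so we may assume that the grammar is strongly connected.

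If no rule has two non-terminals on its right-hand side, then $R=\mathrm{Lin}(Q)$ for the summary $Q$ that is empty on non-terminals. Lemma 10 applies. Otherwise, every non-terminal $A$ has a small derivation $A\Rightarrow^*\alpha A\beta A\gamma$. Choosing small steps for the symbols in $\alpha,\beta,\gamma$ gives (1) for $R_A$.

Take $b_0$ from Lemma 12. Let $R^{\ge}$ be the summary that keeps, for every non-terminal, the steps with a source or target entry at least $b_0$. Cutting run trees at the topmost nodes with labels in $R^\ge$ shows
$$R=\mathrm{Bnd}_{[d],b_0}(R^{\ge}).$$
By Lemma 10, it suffices to prove that $R^\ge$ is tame.

Let $a\in R^\ge_A\cap S$. Shrink $S$ around $a$ so that one of the first $2d$ coordinates is at least $b_0$ throughout. Then $R_A$ and $R^\ge_A$ agree on $S$. So it suffices to find a small linear $L$ with $a\in L\subseteq S$ that $R_A$ fills, or a tame subset of $R_A$ that contains $a$. Apply Lemma 8 to $R_A$.

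In case (I), apply Lemma 12 with a small $T$ above the entries of $a$ on $J$. Either $a$ lies in the tame set $Y$, or it has a small $J$-pump and $R_A$ fills $L$.

In case (F), let $\mu(X)=\min\varphi\Delta(R_X)$. The minimum exists and is small, because $R_X$ and $C_{AX}$ have small elements. We give the nodes of a run tree weights in $\mathbb N$:

- a leaf $\tau$ with label $u$ has weight $\varphi\Delta(u)-\mu(\tau)$;
- an inner node with rule $B\to XX'$ has weight $\mu(X)+\mu(X')-\mu(B)$.

The weights in a run tree for $X$ with root label $u$ sum to $\varphi\Delta(u)-\mu(X)$.

Keep only the rules and the terminal steps of weight zero, and let $R^0$ be the relations of the resulting grammar. Then $\varphi\Delta$ is constant on every $R^0_B$. It is not constant on $R_B$, since $\Delta(R_B)$ contains a translate of $\Delta(R_A)$. So the rank has dropped, and (2) for $r-1$ applies to $R^0$. For $r=0$, case (F) cannot occur.

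A run tree for $a$ has a small number of nodes of positive weight. These nodes and their lowest common ancestors cut the tree into a small number of pieces. Each piece is a subtree with label in $R^0$ or a path described by $C(R^0)$. Consider the small formula that assembles arbitrary such pieces in the same pattern, using the rules and terminal relations at the cut nodes. It defines a subset of $R_A$ that contains $a$. This set is tame by Lemmas 4 and 10.

For given $S$ and $a$, we used the hypothesis for $r-1$ at most once. Everything before and after it costs a constant number of applications of $\Phi_{d-1}$. The exponent is thus at most $c_{r-1}q+c$, with $c_{-1}=0$, and we can take $c_r=c_{r-1}+c$. ∎

The constants are primitive recursive in $d$ and $m$, as promised. The inductions on $|K|$, $|I|$, and the rank have depth at most $2d+m+1$, and each of their steps nests a fixed number of earlier results. The induction on $d$ for grammars never increases $2d+m$.

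### 6.2 Nested Grammars

The bound in [6] is stated for an auxiliary model, nested grammar vector addition systems (NGVAS). Our bound also holds for this model. We use induction on the nesting depth, with one output that counts the leaves on all levels of a derivation.

In a non-linear NGVAS, the relation of every child is closed under shifts on a common set of counters, and the other counters are tracked in the non-terminals. Proposition 3 applies. In a linear NGVAS, the same holds separately for the children on the left and on the right, apart from the two children of the exit rule. We fold the grammar as in Section 5.2, apply Proposition 2, and attach the exit children by Lemma 4. The conditions on source, target, and effect are Presburger constraints.

Each level costs $c$ applications of $\Phi_d$. A non-empty NGVAS of unary size $n$ therefore has a derivation of a run of size at most $\Phi_d^{cn}(F_0)(n)\le F_{\omega^{d+1}}(cn)$. So NGVAS emptiness is in $\mathfrak F_{\omega^{d+1}}$ as well.

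## 7 Conclusion

We proved that context-free composition preserves tameness, and obtained the decidability of PVASS reachability from the resulting bound on shortest runs. The proof also shows where the bound exceeds Ackermann. Storing a counter in the non-terminals may create a long chain of non-linear components, and handling this chain is what takes us from $\Phi_{d-1}$ to $\Phi_d$. Our argument does not settle whether reachability itself needs this much time.
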